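\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Rb}{\mathbb R}
\newcommand*{\Hc}{\mathcal H}
\newcommand*{\Tc}{\mathcal T}
\newcommand*{\om}{\omega}
\newcommand*{\tom}{\widetilde\omega}
\newcommand*{\wt}{\widetilde}
\newcommand*{\vr}{\varrho}
\newcommand*{\un}{\underline}
\newcommand*{\omin}{\omega^{\min}}
\newcommand*{\omax}{\omega^{\max}}
\newcommand*{\Ev}{\mathbf E}
\newcommand*{\Pv}{\mathbf P}
\newcommand*{\Vv}{\mathbf{Var}}
\newcommand*{\Cov}{\mathbf{Cov}}
\newcommand*{\ind}{\mathbf 1}
\newcommand*{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Cube root fluctuations in deposition processes\\ without microscopic concavity}
\author{Claude}
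\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the attractive nearest neighbor deposition processes with product
stationary distributions studied by Bal\'azs, Komj\'athy and Sepp\"al\"ainen,
a class that contains exclusion, zero range, misanthrope and bricklayers
processes. We prove that at every density where the hydrodynamic flux has
nonzero second derivative, the current across the characteristic fluctuates on
the scale $t^{1/3}$ and the second class particle on the scale $t^{2/3}$. The
hypothesis of microscopic concavity is not needed. The bounds hold for moments
of every order, and they match the amplitudes of KPZ scaling theory up to
constants that do not depend on the process. Where the second derivative
vanishes, the two exponents are at most $1/4$ and $1/2$. The proof rests on a
multiscale covariance inequality for monotone functions of the height profile.
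\end{abstract}

\noindent{\bf Keywords:} Interacting particle systems, KPZ exponents, second
class particle, superdiffusivity, zero range process, bricklayers process

\medskip
\noindent{\bf 2020 Mathematics Subject Classification:} 60K35, 82C22

\section{Introduction}

This paper concerns equilibrium fluctuations of attractive particle systems on
$\Zb$ that conserve the number of particles. Such a system has a hydrodynamic
flux $\Hc$, and at density $\vr$ small disturbances travel at the
characteristic speed $\Hc'(\vr)$. The prediction of \cite{vBKS} is that the
single condition $\Hc''(\vr)\ne0$ makes the disturbances spread on the scale
$t^{2/3}$. The current across a characteristic then fluctuates on the scale
$t^{1/3}$. According to KPZ scaling theory \cite{KMH}, the amplitudes depend on
the model only through $\Hc''(\vr)$ and the variance of an occupation number.
Rigorous work on these predictions has followed three lines.

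\medskip
\emph{Exact solutions.} Limit distributions are known for integrable models. In
the stationary setting see \cite{FS} for the totally asymmetric simple
exclusion process and \cite{Agg} for the asymmetric one (ASEP).

\medskip
\emph{Resolvent estimates.} Variational methods \cite{LQSY,QV2} apply to general
lattice gases with Bernoulli invariant measures. In the sense of Laplace
transforms they place the diffusivity between $t^{1/4}$ and $t^{1/2}$, the
predicted order being $t^{1/3}$. For finite range exclusion the predicted order
was obtained, in the same sense, by comparison with the nearest neighbor case
\cite{QV1}.

\medskip
\emph{Couplings.} The probabilistic method of \cite{CG} gave the correct
exponents for ASEP \cite{BS2} and for the constant rate zero range process
\cite{BK}. Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS} formulated it for
a wide class of deposition processes. Their Theorem 2.3 gives the order
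$t^{2m/3}$ for the $m$-th absolute central moment of the second class particle,
$1\le m<3$, under a hypothesis called \emph{microscopic concavity}. This asks
for a coupling that orders second class particles at different densities,
together with tail bounds on certain random labels. The hypothesis, or its
convex analogue, was verified for ASEP, for totally asymmetric zero range
processes with concave rates whose increments decay geometrically \cite{BKS},
and for the exponential bricklayers process \cite{BKS2}. Later work also relies
on structure of this kind. Landon and Sosoe \cite{LS} use microscopic concavity
to prove exponential tail bounds for ASEP and the stochastic six vertex model.
Landon, Noack and Sosoe \cite{LNS} obtain the variance exponent for
non-integrable interacting diffusions, under a condition that compares the
third derivative of the potential with the second.

\medskip
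We prove the predicted orders for the entire class of \cite{BKS}. Microscopic
concavity is dropped, and so is the a priori tail bound on the second class
particle assumed there. The flux may change convexity, jumps may go both ways,
and the rates may be unbounded. We treat all moments, of the current as well as
of the second class particle, and the constants are universal once the
predicted amplitudes are factored out. To our knowledge even the order of the
current variance is new for the totally asymmetric zero range process with a
general concave rate, the case singled out in \cite{BKS} as the next to be
treated.

The proof does not couple different densities. The order property it uses is
that two second class particles, added separately to the \emph{same}
configuration, never cross. Hence the height at time $t$ is a monotone function
of the initial heights. We bound the covariance of any such function with the
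nonlinear part of the current by its covariances with linear functions, and
the latter are probabilities for the second class particle. If $\xi(t)$ denotes
the spread of this particle, the outcome is the inequality
$(\xi^2)'\le C\xi^{1/2}$, which integrates to $\xi\le Ct^{2/3}$.

Several ingredients have precedents. The identities that link the second class
particle to covariances are from \cite{BS1}. Bounding covariances of monotone
functions by those of linear ones is in the spirit of Newman's inequality
\cite{New}. The successive doubling of blocks is borrowed from the second order
Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}, although we
estimate each step by monotonicity instead of a Dirichlet form. Integration by
parts was used for higher moments of a polymer free energy in \cite{NS}.

We do not identify limit distributions, and we do not obtain exponential tail
bounds. For ASEP the results of \cite{Agg,LS} are stronger in these respects.

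\medskip
Section \ref{sc:def} defines the processes and states the results. The
covariance inequality is proved in Section \ref{sc:cov}, the upper bounds in
Section \ref{sc:ub}, and the lower bounds in Section \ref{sc:lb}. Section
\ref{sc:lln} proves the Strong Law for the second class particle. The Appendix
constructs the stationary dynamics.

\subsubsection*{Notation}
We write $\wt X=X-\Ev X$ and $\|X\|_r=(\Ev|X|^r)^{1/r}$. There are two kinds of
finite positive constants, and both may change from line to line. A constant
$A$ depends only on the exponents $m$ and $r$ in use. A constant $C$ may also
depend on the rates and the density. Neither depends on time, position or block
size.

\section{Definitions and results}\label{sc:def}

\subsection{The processes}

Fix extended integers $\omin\le0$ and $\omax\ge1$, and let $I$ be the set of
integers in $[\omin,\omax]$. A configuration $\un\om\in I^\Zb$ records the
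negative gradients $\om_i=h_{i-1}-h_i$ of an integer height profile. There are
two moves at the edge $(i,i+1)$, which we call edge $i$:
\[
\begin{aligned}
h_i&\to h_i+1,&(\om_i,\om_{i+1})&\to(\om_i-1,\om_{i+1}+1)
  &&\text{at rate }p(\om_i,\om_{i+1}),\\
h_i&\to h_i-1,&(\om_i,\om_{i+1})&\to(\om_i+1,\om_{i+1}-1)
  &&\text{at rate }q(\om_i,\om_{i+1}).
\end{aligned}
\]
They are particle jumps to the right and to the left. With the normalization
$h_0(0)=0$, the height $h_x(t)$ is the net particle current across the
space-time segment from $(\frac12,0)$ to $(x+\frac12,t)$. Put $j=p-q$ and
$c=p+q$. The following conditions, which go back to \cite{Coc}, are those of
\cite{BKS}.
\begin{itemize}
\item[(A1)] A move that would leave $I\times I$ has rate zero.
\item[(A2)] $p$ is nondecreasing in its first variable and nonincreasing in its
second. The opposite holds for $q$.
\item[(A3)] $c(x,y)+c(y,z)+c(z,x)=c(x,z)+c(z,y)+c(y,x)$ for $x,y,z\in I$.
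\item[(A4)] $p(y,z)=s_p(y,z+1)f(y)$ and $q(y,z)=s_q(y+1,z)f(z)$. Here $s_p$ and
$s_q$ are symmetric, and are zero if an argument exceeds $\omax$. The function
$f$ is nondecreasing and positive, except that $f(\omin)=0$ if $\omin$ is
finite.
\end{itemize}

\subsection{Stationary distributions and the flux}

Let $\bar\theta=\lim_{z\to\infty}\log f(z)$ if $\omax=\infty$, and
$\bar\theta=\infty$ otherwise. Let $\un\theta=\lim_{z\to-\infty}\log f(z)$ if
$\omin=-\infty$, and $\un\theta=-\infty$ otherwise. We assume
$\un\theta<\bar\theta$. For $\theta$ between these values, the relation
\[
\mu^\theta(z+1)/\mu^\theta(z)=e^\theta/f(z+1)
\]
defines a probability distribution on $I$. Its mean is a smooth increasing
function of $\theta$ with range $(\omin,\omax)$, and the derivative of the mean
is the variance \cite[Appendix B]{BKS}.

From now on we fix a density $\vr\in(\omin,\omax)$. Let $\mu$ be the
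distribution in this family with mean $\vr$, let $\chi$ be its variance, and let
$\un\mu=\mu^{\otimes\Zb}$. The ratios $\mu(z+1)/\mu(z)$ are nonincreasing. If
$I$ is unbounded on the right they end up below $1$, and if $I$ is unbounded on
the left they start above $1$. So $\mu$ has exponential tails, and for $z\in I$,
\begin{equation}\label{eq:tail}
\sum_{w\ge z}\mu(w)\le C\mu(z)\quad(z\ge0),\qquad
\sum_{w\le z}\mu(w)\le C\mu(z)\quad(z\le0).
\end{equation}
The last condition is also a standing assumption of \cite{BKS}.
\begin{itemize}
\item[(A5)] The rates $p(\om_0,\om_1)$ and $q(\om_0,\om_1)$ have finite moments
of all orders under $\un\mu$.
\end{itemize}

The flux is $\Hc(\vr)=\Ev j(\om_0,\om_1)$. It is smooth near $\vr$, because (A5)
allows differentiation in $\theta$ under the expectation. We abbreviate
$\Hc=\Hc(\vr)$, $V=\Hc'(\vr)$ and $\Hc''=\Hc''(\vr)$. The first two
$\theta$-derivatives give
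\begin{equation}\label{eq:deriv}
\begin{aligned}
\Ev\bigl[\wt j(\om_0,\om_1)(\tom_0+\tom_1)\bigr]&=\chi V,\\
\Ev\bigl[\wt j(\om_0,\om_1)(\tom_0+\tom_1)^2\bigr]&=\chi^2\Hc''+V\,\Ev\tom_0^3.
\end{aligned}
\end{equation}

\subsection{Basic coupling and the second class particle}

Attach to each edge $i$ independent unit intensity Poisson processes
$\Pi_i^+$ and $\Pi_i^-$ on $(0,\infty)^2$, whose points we call \emph{marks}. A
\emph{solution} is an adapted process in which each $h_i$ jumps finitely often
in bounded time, according to this rule: $h_i$ goes up at time $s$ exactly when
$\Pi_i^+$ has a mark $(s,v)$ with $v\le p(\om_i(s-),\om_{i+1}(s-))$, and it goes
down in the same way with $\Pi_i^-$ and $q$. Solutions driven by the same marks
are in \emph{basic coupling}.

Let $\un\om^N$ be the solution on the ring with sites $-N<i\le N$ that uses the
same initial values and marks as the process on $\Zb$. Let $h^N_x(t)$ be
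$h_x(0)$ plus its net current across edge $x$. Write $\un\delta_y$ for the
configuration with a single particle, at $y$. The next proposition is proved in
the Appendix.

\begin{pr}\label{pr:con}
A solution can be defined for $\un\mu$-almost every initial configuration, so
that the following hold when $\un\om(0)$ has law $\un\mu$.
\begin{itemize}
\item[\rm(a)] The process $\un\om(\cdot)$ is stationary in space and time, and it
is the only solution with law $\un\mu$ at all times. The heights have all
moments, and $\Ev h_x(t)=\Hc t-\vr x$. The ring processes are stationary too.
\item[\rm(b)] For fixed $t_0,r,k$ we have
$\|h_x(t)-h^N_x(t)\|_r=O(N^{-k})$, uniformly over $t\le t_0$ and $|x|\le N/2$.
\item[\rm(c)] For $a\in\Zb$ and $t>0$, the right-continuous version of
$(\om_{a-i}(t-s))_{i\in\Zb,\,s\le t}$ has the law of
$(\om_i(s))_{i\in\Zb,\,s\le t}$.
\item[\rm(d)] Almost surely, for each $y$ with $\om_y(0)<\omax$, the solution
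started from $\un\om(0)+\un\delta_y$ has the form
$\un\om(t)+\un\delta_{Q_y(t)}$. If its initial heights are taken to be
$h_x(0)+\ind\{y>x\}$, then its heights at time $t$ are
$h_x(t)+\ind\{Q_y(t)>x\}$. Moreover,
\begin{equation}\label{eq:order}
Q_y(t)\le Q_z(t)\qquad\text{for }y<z.
\end{equation}
\end{itemize}
\end{pr}

Following \cite{BS1,BKS}, define the probability distribution
\[
\widehat\mu(z)=\chi^{-1}\sum_{w>z}(w-\vr)\mu(w),\qquad z\in I.
\]
The \emph{second class particle} $Q(t)$ is $Q_0(t)$ for the initial law that has
marginal $\widehat\mu$ at the origin and $\mu$ at all other sites. Heights and
occupation numbers under $\Ev$ always refer to the stationary process.

For Lipschitz $\Psi$, summation by parts gives
$\Ev[\tom_0\Psi(\om_0)]=\chi\sum_z\widehat\mu(z)(\Psi(z+1)-\Psi(z))$. Combining
this with (d) and the normalization $h_0(0)=0$,
\begin{equation}\label{eq:lin}
\Ev[h_x(t)\tom_y(0)]=
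\begin{cases}
\phantom{-}\chi\Pv\{y+Q(t)>x\},&y\le0,\\
-\chi\Pv\{y+Q(t)\le x\},&y>0.
\end{cases}
\end{equation}
A difference in $x$ yields the identity of \cite{BS1},
\begin{equation}\label{eq:2pt}
\Cov(\om_x(t),\om_0(0))=\chi\Pv\{Q(t)=x\}.
\end{equation}
By (b), translated to $x$, the variable $\om_x(t)$ is within $O(|x|^{-k})$ in
$L^2$ of one that is independent of $\om_0(0)$. So $\Pv\{Q(t)=x\}$ decays faster
than any power of $|x|$, uniformly on bounded time intervals.

\subsection{Results}

Set
\[
\kappa=\chi^{1/2}|\Hc''|,\qquad\lambda(t)=(\kappa t)^{2/3}.
\]

\begin{tm}\label{tm:main}
For each $m>0$ there is a finite constant $A_m$, depending on $m$ alone, such
that the following holds for all rates and densities that satisfy
{\rm(A1)--(A5)}.
\begin{itemize}
\item[\rm(i)] If $\Hc''(\vr)\ne0$, then
\begin{gather*}
\frac1{A_m}\le\liminf_{t\to\infty}\frac{\Ev|Q(t)-Vt|^m}{\lambda(t)^m}
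\le\limsup_{t\to\infty}\frac{\Ev|Q(t)-Vt|^m}{\lambda(t)^m}\le A_m,\\
\frac1{A_m}\le\liminf_{t\to\infty}
\frac{\Ev|\wt h_{\fl{Vt}}(t)|^m}{(\chi\lambda(t))^{m/2}}
\le\limsup_{t\to\infty}
\frac{\Ev|\wt h_{\fl{Vt}}(t)|^m}{(\chi\lambda(t))^{m/2}}\le A_m.
\end{gather*}
\item[\rm(ii)] If $\Hc''(\vr)=0$, then for every $\varepsilon>0$, as
$t\to\infty$,
\[
\Ev|Q(t)-Vt|^m=O(t^{m/2+\varepsilon}),\qquad
\Ev|\wt h_{\fl{Vt}}(t)|^m=O(t^{m/4+\varepsilon}).
\]
\end{itemize}
\end{tm}

Independent random walks show that the exponents in (ii) cannot be lowered. The
corollaries below assume only (A1)--(A5). The first is the case $m=2$, together
with \eqref{eq:2pt}.

\begin{cor}[Current variance and diffusivity]
The variance of $h_{\fl{Vt}}(t)$ is of order $t^{2/3}$ if and only if
$\Hc''(\vr)\ne0$. The same condition is necessary and sufficient for the
diffusivity
\[
(\chi t)^{-1}\sum_x(x-Vt)^2\,\Cov(\om_x(t),\om_0(0))
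\]
to be of order $t^{1/3}$.
\end{cor}

\begin{cor}[Strong Law for the second class particle]\label{cr:lln}
Almost surely, $Q(t)/t\to V$.
\end{cor}

In \cite{BKS} the Strong Law needs bounded increments of the rates, in addition
to microscopic concavity. We prove it in Section \ref{sc:lln}.

\begin{cor}[Current in other directions]
For $v\in\Rb$ and $m\ge1$,
\[
\bigl\|\wt h_{\fl{vt}}(t)-\wt h_{\fl{vt}-\fl{Vt}}(0)\bigr\|_m=O(t^{1/3}).
\]
Hence $t^{-1/2}\wt h_{\fl{vt}}(t)$ converges, in distribution and with all
moments, to a centered normal variable of variance $\chi|v-V|$.
\end{cor}

Indeed, the difference has the law of $\wt h_{\fl{Vt}}(t)$ by translation
invariance, and the initial height is, up to sign, a sum of i.i.d.\ variables.

\subsection{Examples}

Let $0\le\alpha\le1$ with $\alpha\ne\frac12$, and let $f$ grow at most
exponentially. Then (A5) holds at all densities in both examples.

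The \emph{zero range process} has $I=\{0,1,\dots\}$, $p(y,z)=\alpha f(y)$ and
$q(y,z)=(1-\alpha)f(z)$. Its flux is $(2\alpha-1)e^\theta$. If $f$ is concave or
convex, and not linear, then $\Hc''$ never vanishes \cite[Appendix C]{BKS}, so
part (i) applies at every density. For a general nondecreasing $f$ the flux is
real analytic, and it is affine only when $f$ is linear. Thus for every
nonlinear $f$, part (i) applies outside a discrete set of densities, and part
(ii) applies on that set.

The \emph{bricklayers process} has $I=\Zb$, $f(z)f(1-z)=1$,
$p(y,z)=\alpha(f(y)+f(-z))$ and $q(y,z)=(1-\alpha)(f(-y)+f(z))$. Its flux is
$(2\alpha-1)(e^\theta+e^{-\theta})$. This is analytic, even in $\vr-\frac12$, and
not constant. So again part (i) applies outside a discrete set of densities, for
every nonconstant $f$.

\section{A covariance inequality for ordered functions}\label{sc:cov}

There is no dynamics in this section. We work with finitely many independent
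$\mu$-distributed variables $\om_y$. Let $\Ev_y$ denote integration over
$\om_y$. Let $\Ev_{yz}$ denote conditional expectation given $\om_y+\om_z$ and
all coordinates other than $\om_y,\om_z$. It annihilates functions that change
sign when $\om_y$ and $\om_z$ are exchanged. Fix $r>2$ and put $\gamma=1-1/r$.
We use two standard estimates \cite{Bur}. The first is Rosenthal's inequality:
for a sum over $n$ distinct sites,
\begin{equation}\label{eq:ros}
\Bigl\|\sum\tom_y\Bigr\|_r\le A(\chi n)^{1/2}+Cn^{1/r}.
\end{equation}
The second says that martingale differences $X_i$ satisfy
\begin{equation}\label{eq:mz}
\Bigl\|\sum X_i\Bigr\|_r^2\le A\sum\|X_i\|_r^2.
\end{equation}

Call a function $U$ \emph{regular at $y$} if
$0\le U(\un\om+\un\delta_y)-U(\un\om)\le1$. Call it \emph{ordered} if it is
regular at every site and
\[
U(\un\om+\un\delta_y)\le U(\un\om+\un\delta_z)\qquad\text{for }y<z.
\]
These inequalities are required whenever the configurations in them are
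allowed. Put
\[
\sigma(y)=\chi^{-1}\Ev[U\tom_y].
\]

\begin{lm}\label{lm:pair}
{\rm(i)} Let $U$ be regular at $y$. Then $0\le\sigma(y)\le1$. If $\Ev_yG=0$, and
if $W$ does not depend on $\om_y$, then
\[
|\Ev[UG]|\le C\|G\|_r\,\sigma(y)^\gamma,\qquad
|\Ev[UW\tom_y]|\le\chi\|W\|_r\,\sigma(y)^\gamma.
\]
{\rm(ii)} Let $U$ be ordered and $y<z$. Then $\sigma(y)\le\sigma(z)$. If
$\Ev_{yz}G=0$, and if $W$ depends on neither $\om_y$ nor $\om_z$, then
\begin{align*}
|\Ev[UG]|&\le C\|G\|_r\,(\sigma(z)-\sigma(y))^\gamma,\\
|\Ev[UW(\tom_z-\tom_y)]|&\le\chi\|W\|_r\,(\sigma(z)-\sigma(y))^\gamma.
\end{align*}
The constant $C$ does not depend on $U$, $y$ or $z$.
\end{lm}

\begin{proof}
(i) Let $U'$ be the value of $U$ when $\om_y$ is replaced by an independent copy
$\om_y'$. The difference $U-U'$ has the sign of the integer $\om_y-\om'_y$, and
is no larger in absolute value. Since $1\le1/\gamma\le2$,
\[
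\Ev|U-U'|^{1/\gamma}\le\Ev[(U-U')(\om_y-\om_y')]=2\chi\sigma(y).
\]
As $\Ev[UG]=\Ev[(U-U')G]$, H\"older's inequality gives the first bound. The same
representation of the covariance shows that $Y=\chi^{-1}\Ev_y[U\tom_y]$ lies in
$[0,1]$. Its mean is $\sigma(y)$, so $\|Y\|_{1/\gamma}\le\sigma(y)^\gamma$. Now
use $\Ev[UW\tom_y]=\chi\Ev[WY]$.

(ii) Given $\om_y+\om_z$ and the other coordinates, $U$ is a function of $\om_z$
with increments in $[0,1]$. Resample $(\om_y,\om_z)$ from this conditional law,
and mark the new values by primes. By symmetry
$\Ev_{yz}\om_z=(\om_y+\om_z)/2$. Therefore
\[
\Ev|U-U'|^{1/\gamma}\le\Ev[(U-U')(\om_z-\om_z')]
=\Ev[U(\om_z-\om_y)]=\chi(\sigma(z)-\sigma(y)),
\]
and the first bound follows as before. The conditional version of the middle
equality shows that $Y=\chi^{-1}\Ev_y\Ev_z[U(\tom_z-\tom_y)]$ is nonnegative. By
the proof of (i) it is at most $1$. This gives the second bound.
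\end{proof}

The function to which we apply these estimates is the nonlinear part of the
reflected current,
\begin{equation}\label{eq:F}
F=j(\om_2,\om_1)-\Hc-V\tom_1.
\end{equation}
By \eqref{eq:deriv} it is orthogonal to constants and to $\om_1+\om_2$. We first
put it in a normal form.

\begin{lm}\label{lm:normal}
There are functions $K,G_{12},G_{13},G_{23}$ of $(\om_1,\om_2,\om_3)$, with
finite moments of all orders, such that
\[
F=\tfrac12\Hc''\,\tom_1\tom_2+K+G_{12}+G_{13}+G_{23},
\]
$\Ev_yK=0$ for $y=1,2,3$, and $\Ev_{yz}G_{yz}=0$ for each pair.
\end{lm}

\begin{proof}
All functions in this proof have finite moments of all orders. Write $G\sim G'$
if $G-G'$ is a sum of functions, each annihilated by one of
$\Ev_{12},\Ev_{13},\Ev_{23}$.

\emph{Step 1.} For a function $\phi$ on $I$ with $\mu$-mean zero, define
\[
\Tc\phi(z)=\frac1{\mu(z)}\sum_{w>z}\phi(w)\mu(w)
=-\frac1{\mu(z)}\sum_{w\le z}\phi(w)\mu(w).
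\]
By H\"older's inequality and \eqref{eq:tail},
$|\Tc\phi(z)|^n\mu(z)\le C_n\sum_{w\ge z}|\phi(w)|^n\mu(w)$ for $z\ge0$. For
$z<0$ the same holds with the sum over $w\le z$. Consequently
\[
\Ev|\Tc\phi(\om_0)|^n\le C_n\Ev\bigl[(1+|\om_0|)|\phi(\om_0)|^n\bigr].
\]
So $\Tc$ preserves finiteness of all moments, also when it acts on one variable
of a function of several. For Lipschitz $\Psi$ on $\Zb$, summation by parts gives
\begin{equation}\label{eq:sbp}
\Ev[\phi(\om_0)\Psi(\om_0)]
=\Ev\bigl[\Tc\phi(\om_0)\,(\Psi(\om_0+1)-\Psi(\om_0))\bigr].
\end{equation}
In particular $\Ev\Tc\phi(\om_0)=\Ev[\phi(\om_0)\tom_0]$. For $\iota(z)=z-\vr$
this mean equals $\chi$.

\emph{Step 2.} Suppose that $\phi$ does not depend on $\om_z$, and that
$\Ev_y\phi=\Ev_y[\phi\tom_y]=0$. Let $\Tc_y$ be $\Tc$ acting on the variable
$\om_y$, and set
\[
\phi^{\sharp}=\chi^{-1}\bigl\{(\Tc_y\phi)\,\tom_z-\phi\cdot(\Tc\iota(\om_z)-\chi)\bigr\}.
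\]
By Step 1, $\Ev_y\phi^\sharp=\Ev_z\phi^\sharp=0$. If $w$ is the third site and
$\Ev_w\phi=0$, then also $\Ev_w\phi^\sharp=0$. We claim that
$\phi\sim\phi^\sharp$. Indeed,
\[
\chi(\phi-\phi^\sharp)=\phi\cdot\Tc\iota(\om_z)-(\Tc_y\phi)\,\iota(\om_z).
\]
Multiply by a bounded function $\Psi(\om_y+\om_z)$ and apply $\Ev_y\Ev_z$. Use
\eqref{eq:sbp} in $\om_y$ for the first term and in $\om_z$ for the second. Both
become
\[
\Ev_y\Ev_z\bigl[(\Tc_y\phi)\,\Tc\iota(\om_z)\,
\bigl(\Psi(\om_y+\om_z+1)-\Psi(\om_y+\om_z)\bigr)\bigr].
\]
Hence $\Ev_{yz}(\phi-\phi^\sharp)=0$.

\emph{Step 3.} Decompose
$j(\om_2,\om_1)=\Hc+\phi_1(\om_1)+\phi_2(\om_2)+\psi(\om_1,\om_2)$, where
$\phi_1,\phi_2$ have mean zero and $\Ev_1\psi=\Ev_2\psi=0$. We have
$\phi_2(\om_2)\sim\phi_2(\om_1)$. Subtract from $(\phi_1+\phi_2)(\om_1)$ its
projection on $\tom_1$, and apply Step 2 to the rest with $(y,z)=(1,2)$. This
gives
\[
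j(\om_2,\om_1)\sim\Hc+c_1\tom_1+\psi'(\om_1,\om_2),\qquad
\Ev_1\psi'=\Ev_2\psi'=0.
\]
With the projections $\pi_yG=\chi^{-1}\tom_y\Ev_y[G\tom_y]$, write
\[
\psi'=\pi_2\pi_1\psi'+(1-\pi_1)\psi'+(1-\pi_2)\pi_1\psi'.
\]
The first term is $c_2\tom_1\tom_2$ for a constant $c_2$. Apply Step 2 to the
other two, with $(y,z)=(1,3)$ and $(2,3)$ respectively. We arrive at
\[
j(\om_2,\om_1)\sim\Hc+c_1\tom_1+c_2\tom_1\tom_2+K,
\qquad\Ev_1K=\Ev_2K=\Ev_3K=0.
\]

To identify the constants, take expectations under the product measure with
marginal $\mu'$ of density $\vr'$ close to $\vr$. The conditional laws that
define $\Ev_{yz}$ do not depend on the density, so the terms hidden in $\sim$
have mean zero. The mean of $K$ is
\[
\Ev\Bigl[K\prod_{y=1}^3\Bigl(\frac{\mu'(\om_y)}{\mu(\om_y)}-1\Bigr)\Bigr]
=O(|\vr'-\vr|^3),
\]
by the Cauchy--Schwarz inequality. Comparison with the Taylor expansion of
$\Hc(\vr')$ gives $c_1=V$ and $c_2=\Hc''/2$.
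\end{proof}

The next inequality is the main tool of the paper. In it, and in its
applications, $\ell$ and $L$ range over $1,2,4,\dots$.

\begin{pr}\label{pr:key}
Every ordered function $U$ of $\om_1,\dots,\om_{6L}$ satisfies
\[
|\Ev[UF]|\le\sum_{\ell\le L}b_\ell\,\bigl(\sigma(6\ell)-\sigma(1)\bigr)^\gamma
+b_L\min\{\sigma(6L),\,1-\sigma(1)\}^\gamma,
\]
where $b_\ell=A\chi\kappa\,\ell^{-1/2}+C\ell^{-\gamma}$. The constants do not
depend on $U$ or $L$.
\end{pr}

\begin{proof}
Use Lemma \ref{lm:normal}. By Lemma \ref{lm:pair}(ii) the terms $G_{yz}$
contribute at most $C(\sigma(3)-\sigma(1))^\gamma$, which is covered by the term
$\ell=1$.

Let $G$ be either $\tom_1\tom_2$, with $k=2$, or $K$, with $k=3$. For finite sets
$S_i\subset i+3\Zb$, let $G[S_1,\dots,S_k]$ be the average of
$G(\om_{y_1},\dots,\om_{y_k})$ over $y_i\in S_i$. We use the sets
\[
S_i^\ell=\{i,\,i+3,\,\dots,\,i+3(\ell-1)\},\qquad
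S_i^{2\ell}=S_i^\ell\cup(S_i^\ell+3\ell)\subset[1,6\ell].
\]
Suppose that one of the sets $S_i$ is a singleton $\{y\}$, and that the others
have at least $\ell$ elements. For $G=K$, two applications of \eqref{eq:mz}, one
in each averaged variable, give
\begin{equation}\label{eq:K}
\|K[S_1,S_2,S_3]\|_r\le C\ell^{-1}.
\end{equation}
For $G=\tom_1\tom_2$ the average has the form $W\tom_y$, and \eqref{eq:ros} gives
\begin{equation}\label{eq:W}
\chi\|W\|_r\le A\chi^{3/2}\ell^{-1/2}+C\ell^{-\gamma}.
\end{equation}

We pass from $G=G[S_1^1,\dots,S_k^1]$ to $G[S_1^L,\dots,S_k^L]$ by doubling the
sets in turn. When $S_i^\ell$ is doubled, the other sets have $\ell$ or $2\ell$
elements, and the average changes by
\[
\frac1{2\ell}\sum_{y\in S_i^\ell}
\bigl(G[\dots,\{y+3\ell\},\dots]-G[\dots,\{y\},\dots]\bigr).
\]
Each summand changes sign when $\om_y$ and $\om_{y+3\ell}$ are exchanged. Apply
Lemma \ref{lm:pair}(ii), using the first bound with \eqref{eq:K} for $G=K$, and
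the second with \eqref{eq:W} for $G=\tom_1\tom_2$. Since
$\chi^{3/2}|\Hc''|=\chi\kappa$, the doublings at scale $\ell$ contribute at most
$b_\ell(\sigma(6\ell)-\sigma(1))^\gamma$ to $|\Ev[UF]|$.

The final average $G[S_1^L,\dots,S_k^L]$ is the mean over $y\in S_1^L$ of
$G[\{y\},S_2^L,\dots]$, and each of these terms is annihilated by $\Ev_y$. By
Lemma \ref{lm:pair}(i), \eqref{eq:K} and \eqref{eq:W}, the contribution is at most
$b_L\sigma(6L)^\gamma$. The final average is also orthogonal to every $\om_y$. So
we may replace $U$ by $\sum_y\om_y-U$, which is regular at every site and has
$1-\sigma(y)$ in place of $\sigma(y)$. This gives the alternative bound
$b_L(1-\sigma(1))^\gamma$.
\end{proof}

\section{Upper bounds of the main theorem}\label{sc:ub}

Here is the idea, for the second moment. The rate of growth of $\Vv\,Q(t)$ is
essentially the sum over $x$ of the covariances of $F$ with $h_x(t)$. Let $\xi$
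be the spread of $Q(t)$, and apply Proposition \ref{pr:key} with $L$ of order
$\xi$. Ignore the exponent $\gamma$, which can be taken close to $1$. Scale
$\ell$ contributes $\ell^{-1/2}$ times the probability that $Q(t)$ lies within
distance of order $\ell$ from $x$. The sum of this over $x$ is of order
$\ell^{1/2}$, and the sum over the scales is of order $\xi^{1/2}$. The last term
of the proposition contributes $\xi^{-1/2}$ for about $\xi$ values of $x$, which
is of the same order. Thus $(\xi^2)'\le C\xi^{1/2}$.

\subsection{Moments of the second class particle}

Evaluate $F$ at time zero and define
\[
B(x,t)=\Ev[F\,h_x(t)].
\]

\begin{lm}\label{lm:B}
For all $x$, $t$ and $L$,
\begin{align*}
|B(x,t)|\le{}&\sum_{\ell\le L}b_\ell\,\Pv\{x-6\ell<Q(t)<x\}^\gamma\\
&+b_L\min\bigl(\Pv\{Q(t)>x-6L\},\,\Pv\{Q(t)<x\}\bigr)^\gamma.
\end{align*}
\end{lm}

\begin{proof}
Let $n=6L$ and
\[
U=\Ev\bigl[h_x(t)-h_n(0)\,\big|\,\om_1(0),\dots,\om_n(0)\bigr].
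\]
By Proposition \ref{pr:con}(d), an extra particle at $y\in[1,n]$ increases
$h_x(t)-h_n(0)$ by $\ind\{Q_y(t)>x\}$. So $U$ is ordered, by \eqref{eq:order}.
Since $-h_n(0)=\om_1(0)+\dots+\om_n(0)$, formula \eqref{eq:lin} gives
$\sigma(y)=\Pv\{Q(t)>x-y\}$. The same sum is orthogonal to $F$, so
$B(x,t)=\Ev[UF]$. Apply Proposition \ref{pr:key}.
\end{proof}

With $L=1$ the lemma shows that $B(x,t)$ decays faster than any power of $|x|$,
uniformly on bounded time intervals. Write $\nabla g(x)=g(x)-g(x-1)$.

\begin{lm}\label{lm:evol}
For a polynomial $g$, the function $t\mapsto\Ev g(Q(t))$ is absolutely
continuous, and almost everywhere
\[
\frac d{dt}\Ev g(Q(t))=V\,\Ev\nabla g(Q(t))+\chi^{-1}\sum_x\nabla^2g(x)\,B(x,t).
\]
\end{lm}

\begin{proof}
Put $j_x(s)=j(\om_x(s),\om_{x+1}(s))$ and $\Gamma(x,s)=\Cov(j_x(s),\om_0(0))$.
The process $h_x(t)-h_x(0)-\int_0^tj_x(s)\,ds$ is a martingale. With
\eqref{eq:2pt} this gives
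\[
\chi\Pv\{Q(t)=x\}-\chi\ind\{x=0\}=\int_0^t\bigl(\Gamma(x-1,s)-\Gamma(x,s)\bigr)\,ds.
\]
By Proposition \ref{pr:con}(c) with $a=x+2$, followed by \eqref{eq:F} and
\eqref{eq:2pt},
\begin{align*}
\Gamma(x,s)&=\Cov\bigl(j(\om_2(0),\om_1(0)),\,\om_{x+2}(s)\bigr)\\
&=V\chi\Pv\{Q(s)=x+1\}+B(x+1,s)-B(x+2,s).
\end{align*}
Multiply the first display by $g(x)$, sum over $x$, and sum by parts. All the
series converge absolutely, uniformly on bounded time intervals.
\end{proof}

\begin{pr}\label{pr:Q}
Let $m\ge2$ be an even integer and $r\ge3m$. Then for $t\ge1$,
\[
\|Q(t)-Vt\|_m\le A\lambda(t)+Ct^{r/(2r-2)}.
\]
\end{pr}

\begin{proof}
Let $X=Q(t)-Vt$, and define $\xi=\xi(t)$ by $\xi^m=24^m+\Ev X^m$. For fixed $t$,
split $\Zb$ into the sets
\[
D_0=\{x:|x-Vt|\le R_0\},\qquad D_i=\{x:R_{i-1}<|x-Vt|\le R_i\}\quad(i\ge1),
\]
where $R_i=2^i\xi$. Each $D_i$ has at most $3R_i$ points. On $D_i$ we use Lemma
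\ref{lm:B} with the scale $L$ that satisfies $R_i/48<L\le R_i/24$.

Put $\beta_i=4^m2^{-im}$. For $\ell\le L$ we claim that
\begin{gather*}
\sum_{x\in D_i}\Pv\{x-6\ell<Q(t)<x\}\le6\ell\beta_i,\\
\min\bigl(\Pv\{Q(t)>x-6L\},\,\Pv\{Q(t)<x\}\bigr)\le\beta_i\qquad(x\in D_i).
\end{gather*}
For $i=0$ this is clear, since $\beta_0\ge1$. For $i\ge1$ we have
$|x-Vt|>R_i/2$ and $6L\le R_i/4$. So each event in the first line, and one of
the two events in the second, implies $|X|\ge R_i/4$. The latter has probability
at most $\beta_i$ by Markov's inequality. Each value of $Q(t)$ is counted at most
$6\ell$ times in the first line, and the claim follows.

By H\"older's inequality,
\[
\sum_{x\in D_i}\Pv\{x-6\ell<Q(t)<x\}^\gamma\le(3R_i)^{1/r}(6\ell\beta_i)^\gamma.
\]
The last term of Lemma \ref{lm:B} contributes at most
$3R_ib_L\beta_i^\gamma\le AR_i^{1/r}b_LL^\gamma\beta_i^\gamma$. Since
$\gamma>1/2$ and there are at most $AR_i^{1/r}$ scales,
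\begin{equation}\label{eq:shell}
\sum_{x\in D_i}|B(x,t)|\le AR_i^{1/r}\beta_i^\gamma\sum_{\ell\le L}b_\ell\ell^\gamma
\le\bigl(A\chi\kappa R_i^{1/2}+CR_i^{2/r}\bigr)\beta_i^\gamma.
\end{equation}

Now let $g(x)=(x-Vt)^m$. Expanding in powers of $x$ and using Lemma
\ref{lm:evol},
\[
\frac d{dt}\xi^m=V\,\Ev\bigl[\nabla g(Q(t))-g'(Q(t))\bigr]
+\chi^{-1}\sum_x\nabla^2g(x)B(x,t).
\]
By Taylor's formula the first term is at most
$C\,\Ev(1+|X|)^{m-2}\le C\xi^{m-2}$. On $D_i$ we have
$|\nabla^2g|\le AR_i^{m-2}$. Insert \eqref{eq:shell} and sum over $i$. As
$2/r\le1/2$, both resulting series are dominated by
\[
\sum_i2^{i(m-3/2-m\gamma)}=\sum_i2^{i(m/r-3/2)}<\infty.
\]
Dividing by $m\xi^{m-1}$, we obtain for almost every $t$
\begin{equation}\label{eq:ode}
\xi'\le A\kappa\,\xi^{-1/2}+C\xi^{-1+2/r}.
\end{equation}

Fix $t\ge1$ and a level $Z\ge24=\xi(0)$. Integrate \eqref{eq:ode} from the last
time up to $t$ at which $\xi\le Z$. This gives
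\[
\xi(t)\le Z+A\kappa tZ^{-1/2}+CtZ^{-1+2/r}.
\]
The choice $Z=24+(\kappa t)^{2/3}+t^{r/(2r-2)}$ completes the proof.
\end{proof}

If $\Hc''\ne0$, take $r=3m$. Then $r/(2r-2)\le3/5$, so the second term is
$o(\lambda(t))$. If $\Hc''=0$, take $r$ large. This proves the upper bounds for
$Q(t)$ in Theorem \ref{tm:main} for even $m$, and Jensen's inequality gives them
for all $m>0$.

\subsection{Moments of the height}

Fix $x$ and $t$, and write $h=\wt h_x(t)$. Denote the probabilities in
\eqref{eq:lin} by
\begin{equation}\label{eq:Py}
P_y=\chi^{-1}\bigl|\Ev[h\,\tom_y(0)]\bigr|\le\Pv\{|Q(t)-x|\ge|y|\}.
\end{equation}
The first statement below is the variance identity of \cite{BS1}. It comes out
of the same computation as the second.

\begin{pr}\label{pr:h}
We have $\Vv\,h_x(t)=\chi\,\Ev|Q(t)-x|$. For even $m\ge4$ and
$\zeta=1+\|Q(t)-x\|_m$,
\[
\|\wt h_x(t)\|_m^2\le A\chi\zeta+C\zeta^{2/m}.
\]
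\end{pr}

\begin{proof}
Let $m\ge2$ be even, and let $h^{(n)}$ be the centered version of
$h_{x+n}(t)-h_n(0)$. Then
\[
h-h^{(n)}=\sum_{i=x+1}^{x+n}\tom_i(t)-\sum_{y=1}^n\tom_y(0).
\]
By Proposition \ref{pr:con}(b), for large $n$ the variables $h$ and $h^{(n)}$ are
close in every $L^r$ to functions of disjoint sets of initial values and marks.
Hence $\Ev[h^{m-1}h^{(n)}]\to0$.

The transformation of Proposition \ref{pr:con}(c) with $a=x+1$ takes right jumps
to right jumps. It maps the segment from $(\frac12,0)$ to $(x+\frac12,t)$ onto
itself, and so it leaves the current $h_x(t)$ unchanged. Therefore
$\Ev[h^{m-1}\tom_i(t)]=\Ev[h^{m-1}\tom_{x+1-i}(0)]$, and
\begin{equation}\label{eq:stein}
\Ev h^m=\lim_{n\to\infty}\Bigl(\sum_{y=1-n}^0\Ev[h^{m-1}\tom_y(0)]
-\sum_{y=1}^n\Ev[h^{m-1}\tom_y(0)]\Bigr).
\end{equation}
For $m=2$, formula \eqref{eq:lin} turns this into
$\Ev h^2=\chi\sum_yP_y=\chi\Ev|Q(t)-x|$.

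Let $m\ge4$ and fix $y$. Let $\om_y',\om_y''$ be independent copies of
$\om_y=\om_y(0)$. Let $h',h''$ be the values of $h$ when they replace $\om_y$,
with all other initial values and all marks kept. Set
\[
Y=\tfrac12|h-h'|\,|\om_y-\om_y'|,\qquad
\Delta=|\om_y-\om_y''|+|\om_y'-\om_y''|.
\]
By Proposition \ref{pr:con}(d), $h$ is a monotone $1$-Lipschitz function of
$\om_y$, and the direction of monotonicity depends only on $y$. Hence
\[
\Ev Y=\chi P_y,\qquad Y\le\tfrac12(\om_y-\om_y')^2,\qquad
\max(|h|,|h'|)\le|h''|+\Delta.
\]
It follows that
\begin{align*}
\bigl|\Ev[h^{m-1}\tom_y]\bigr|
&=\tfrac12\bigl|\Ev\bigl[(h^{m-1}-(h')^{m-1})(\om_y-\om_y')\bigr]\bigr|\\
&\le A\,\Ev\bigl[Y|h''|^{m-2}\bigr]+A\,\Ev\bigl[Y\Delta^{m-2}\bigr].
\end{align*}
The variable $h''$ does not depend on $(\om_y,\om_y')$. The integral of $Y$ over
this pair is at most $\chi$ and has mean $\chi P_y$, so its $L^{m/2}$ norm is at
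most $\chi P_y^{2/m}$. By H\"older's inequality the first expectation is at most
$\chi\|h\|_m^{m-2}P_y^{2/m}$. The second is at most
\[
(\Ev Y)^{1/2}\bigl(\Ev[Y\Delta^{2m-4}]\bigr)^{1/2}\le CP_y^{1/2}\le CP_y^{2/m}.
\]
By \eqref{eq:Py} and Markov's inequality, $P_y^{2/m}\le\min(1,\zeta^2/y^2)$, and
the sum of this over $y$ is at most $A\zeta$. So \eqref{eq:stein} gives
$\|h\|_m^m\le(A\chi\|h\|_m^{m-2}+C)\zeta$, which implies the claim.
\end{proof}

Take $x=\fl{Vt}$ and insert the bounds for $Q(t)$. With Jensen's inequality this
proves the remaining upper bounds of Theorem \ref{tm:main}.

\section{Lower bounds of the main theorem}\label{sc:lb}

The curvature of the flux forces the height to be correlated with the square of
the initial mass fluctuation in a long interval. In the limit of an infinite
interval the covariance can be computed, and it is of order $t$. The upper bound
shows that most of it comes from sites within distance of order $t^{2/3}$ of the
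origin. The squared mass fluctuation in such an interval is of order $t^{2/3}$,
so the height must fluctuate by at least a multiple of $t^{1/3}$.

Assume $\Hc''\ne0$. Let $x=\fl{Vt}$ and $h=\wt h_x(t)$, and define for positive
integers $R$
\[
\Sigma_R=\sum_{-R<y\le R}\tom_y(0),\qquad a(R)=\Ev[h\,\Sigma_R^2].
\]

\begin{lm}\label{lm:ainf}
The limit $a(\infty)=\lim_{R\to\infty}a(R)$ exists and equals
\[
t\chi^2\Hc''+(Vt-x)\,\Ev\tom_0^3.
\]
\end{lm}

\begin{proof}
Since $\|\Sigma_N^2\|_2=O(N)$, Proposition \ref{pr:con}(b) allows us to replace
$h$ by $\wt h^N_x(t)$ in $a(N)$, with an error that tends to zero. Now $h^N_x(t)$
is the sum of $h_x(0)$, a martingale started at zero, and
$\int_0^tj(\om^N_x(s),\om^N_{x+1}(s))\,ds$. The first term contributes
$-x\,\Ev\tom_0^3$, and the martingale contributes nothing. On the ring the total
mass is conserved, so $\Sigma_N$ can be evaluated at time $s$ instead of time
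zero. By stationarity and independence the integral contributes
\[
t\,\Ev\bigl[\wt j(\om_0,\om_1)\,\Sigma_N^2\bigr]
=t\,\Ev\bigl[\wt j(\om_0,\om_1)(\tom_0+\tom_1)^2\bigr].
\]
Apply \eqref{eq:deriv}.
\end{proof}

\begin{lm}\label{lm:atail}
With an absolute constant $A$,
\[
|a(\infty)-a(R)|\le\bigl(A\chi^{3/2}R^{-3/2}+CR^{-7/4}\bigr)\,\|Q(t)-x\|_4^3.
\]
\end{lm}

\begin{proof}
Let $D=(-2R,-R]\cup(R,2R]$. For $y\in D$ put
$W_y=\Sigma_{2R}+\Sigma_R-\tom_y(0)$, which does not depend on $\om_y(0)$. Since
$\Ev h=0$,
\[
a(2R)-a(R)=\sum_{y\in D}
\Bigl(\Ev[h\,W_y\tom_y(0)]+\Ev\bigl[h\,(\tom_y(0)^2-\chi)\bigr]\Bigr).
\]
Let $U$ be the conditional expectation of $h$ given the initial values in
$(-2R,2R]$. By Proposition \ref{pr:con}(d), $U$ is regular at each $y\le0$, and
$-U$ is regular at each $y>0$. In both cases $\sigma(y)=P_y$. Apply Lemma
\ref{lm:pair}(i) with $r=4$, and bound $\|W_y\|_4$ by \eqref{eq:ros}. By
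\eqref{eq:Py} and Markov's inequality,
\begin{align*}
|a(2R)-a(R)|&\le\sum_{y\in D}\bigl(A\chi^{3/2}R^{1/2}+CR^{1/4}\bigr)P_y^{3/4}\\
&\le\bigl(A\chi^{3/2}R^{3/2}+CR^{5/4}\bigr)R^{-3}\|Q(t)-x\|_4^3.
\end{align*}
Sum this over $R,2R,4R,\dots$.
\end{proof}

\begin{proof}[Proof of the lower bounds of Theorem \ref{tm:main}]
Write $\lambda=\lambda(t)$, and note that
$t\chi^2|\Hc''|=(\chi\lambda)^{3/2}$. By Proposition \ref{pr:Q},
$\|Q(t)-x\|_4\le A\lambda$ for large $t$. Take $R=\lceil b\lambda\rceil$. Lemmas
\ref{lm:ainf} and \ref{lm:atail} give
\[
|a(R)|\ge\bigl(1-Ab^{-3/2}-o(1)\bigr)(\chi\lambda)^{3/2}\qquad(t\to\infty).
\]
Fix an absolute constant $b$ so large that $|a(R)|\ge\frac12(\chi\lambda)^{3/2}$
for large $t$. On the other hand, by \eqref{eq:ros}, for large $t$
\[
|a(R)|\le\|h\|_2\|\Sigma_R\|_4^2\le A\chi\lambda\|h\|_2.
\]
Hence $\Vv\,h_x(t)\ge\chi\lambda/A$. By Proposition \ref{pr:h},
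$\Ev|Q(t)-Vt|\ge\lambda/A-1$.

Jensen's inequality now gives the lower bounds for $m\ge2$ in the case of the
height, and for $m\ge1$ in the case of $Q(t)$. For smaller $m$ use H\"older's
inequality in the forms
\[
\|h\|_2\le\|h\|_m^{\vartheta}\|h\|_4^{1-\vartheta},\qquad
\|X\|_1\le\|X\|_m^{\vartheta'}\|X\|_2^{1-\vartheta'},
\]
where $X=Q(t)-Vt$ and $\vartheta,\vartheta'\in(0,1)$ depend only on $m$. Together
with the upper bounds they give lower bounds whose constants depend only on $m$.
\end{proof}

\section{The Strong Law for the second class particle}\label{sc:lln}

\begin{proof}[Proof of Corollary \ref{cr:lln}]
Let $\tau$ be as in Lemma \ref{lm:quiet} below. Theorem \ref{tm:main} with $m=4$
gives $\Pv\{|Q(t)-Vt|>\varepsilon t\}=O(t^{-4/3})$. By the Borel--Cantelli lemma,
$Q(n\tau)/(n\tau)\to V$ almost surely.

By Lemma \ref{lm:quiet} and Borel--Cantelli, the stationary process almost surely
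has the following property for all large $n$. In every block of
$\lceil\sqrt n\,\rceil$ consecutive edges inside $[-n^2,n^2]$, the number of jumps
during $(n\tau,(n+1)\tau]$ is less than half the number of edges. The two
processes whose difference is $Q$ have initial laws that are absolutely
continuous with respect to $\un\mu$, so both have this property. Hence on each
side of $Q(n\tau)$, within distance $\sqrt n+1$, there is an edge at which
neither process jumps during that time interval. The second class particle cannot
cross such an edge. So $|Q(t)-Q(n\tau)|\le\sqrt n+1$ for
$n\tau\le t\le(n+1)\tau$, and the result follows.
\end{proof}

\appendix
\section{Construction of the stationary process}

We prove Proposition \ref{pr:con}, starting with the ring. For allowed moves,
(A4) gives
\begin{align*}
\mu(y)\mu(z)\,p(y,z)&=\mu(y-1)\mu(z+1)\,p(z+1,y-1),\\
\mu(y)\mu(z)\,q(y,z)&=\mu(y+1)\mu(z-1)\,q(z-1,y+1).
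\end{align*}
Thus the rates reversed with respect to the product measure are those of the
mirror image of the process. By (A3), $c(y,z)-c(z,y)=d(y)-d(z)$ with
$d(y)=c(y,0)-c(0,y)$. So a configuration on the ring and its mirror image have
the same total jump rate. It follows that the product measure solves the balance
equations. The mean total jump rate is finite, so the jump chain has a finite
invariant measure, and the ring process does not explode. It is therefore
stationary, and its time reversal is its mirror image.

Call a solution, on a ring or on $\Zb$, an \emph{equilibrium solution} if its law
at every time is the product of copies of $\mu$.

\begin{lm}\label{lm:quiet}
Fix $\tau>0$ with $\tau\,\Ev c(\om_0,\om_1)\le1/4$. In an equilibrium solution,
let $J$ be the number of jumps at $n$ given consecutive edges during a given time
interval of length $\tau$. For every positive integer $k$ we have
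$\|J\|_k\le C_kn$ and $\Pv\{J\ge n/2\}\le C_kn^{-k}$. The constants do not depend
on the size of the ring.
\end{lm}

\begin{proof}
Write $J=\Lambda+M$, where $\Lambda$ is the time integral of the sum of the
rates $c$ at these edges. Then $\Ev\Lambda\le n/4$. At a fixed time the rates at
even edges are independent, and so are those at odd edges. By (A5),
\eqref{eq:mz} and Minkowski's inequality in time,
$\|\wt\Lambda\|_{2k}\le C_k\sqrt n$. The term $M$ is the increment of a
martingale with unit jumps and predictable quadratic variation $\Lambda$. The
Burkholder--Rosenthal inequality gives
$\Ev M^{2k}\le C_k(\Ev\Lambda^k+1)\le C_kn^k$. Both claims follow, the second by
Markov's inequality.
\end{proof}

Given two solutions and a time interval, call an edge \emph{quiet} if neither
solution jumps there. For two equilibrium solutions, the lemma shows that a block
of $n$ edges contains a quiet edge with probability at least $1-2C_kn^{-k}$.
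Between two quiet edges there are finitely many jumps, and they do not depend on
what happens outside. So two solutions in basic coupling that agree there at the
start of the interval make the same jumps there throughout it.

\begin{proof}[Proof of Proposition \ref{pr:con}]
Consider two equilibrium solutions in basic coupling with the same initial values
on $(-N,N]$. Each may live on $\Zb$ or on a ring that contains these sites. Cover
$[0,t_0]$ by $u$ consecutive intervals of length $\tau$. For large $N$, choose $u$
disjoint blocks of $\fl{N/(3u)}$ edges in $(N/2,N)$, and likewise in
$(-N,-N/2)$. Assign to the $i$-th time interval the $i$-th block on each side,
counted from the outside. With probability $1-O(N^{-k})$ every block has an edge
that is quiet during its time interval. On this event, by induction on $i$, the
two solutions make the same jumps at all edges $|x|\le N/2$ up to time $t_0$.

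Apply this to the rings $N$ and $N+1$. By Borel--Cantelli, the ring processes are
almost surely eventually independent of $N$ on each bounded space-time set. The
limit is an equilibrium solution on $\Zb$. The same comparison shows that it is
the only one, and so it is covariant under translations. Stationarity and (c)
pass to the limit from the rings. The moment bounds and the mean in (a) follow
from Lemma \ref{lm:quiet} and the martingale decomposition of $h_x$. Part (b)
follows from the comparison, the moment bounds and the Cauchy--Schwarz
inequality.

It remains to prove (d). Since $\mu$ is positive on $I$, almost sure properties
of the stationary process remain true after finitely many initial values are
changed. Apply Lemma \ref{lm:quiet} and Borel--Cantelli to the blocks $[n,2n)$
and $[-2n,-n)$. They show that the solutions started from $\un\om(0)$ and
$\un\om(0)+\un\delta_y$ have, in each time interval $(i\tau,(i+1)\tau]$, quiet
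edges arbitrarily far in both directions. So we may argue one jump at a time.

Suppose that the two configurations are $\un\om$ and $\un\om+\un\delta_Q$. Their
rates at edge $i$ agree unless $Q\in\{i,i+1\}$. If $Q=i$, then by (A2) a jump of
only one of them is a right jump of the larger or a left jump of the smaller.
Either one moves $Q$ to $i+1$, and raises the height difference at $i$ from $0$
to $1$. If $Q=i+1$, such a jump is a right jump of the smaller or a left jump of
the larger. Either one moves $Q$ to $i$, and lowers the height difference at $i$
from $1$ to $0$. This proves the first two claims of (d).

The move of $Q$ at a mark is determined by $\un\om$, $Q$ and the mark. So $Q_y$
and $Q_z$ stay together once they meet. To cross without meeting, they would have
to exchange the positions $i$ and $i+1$ at a single mark. By the description
above, one of these two moves requires that $\un\om$ jumps at this mark, and the
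other requires that it does not. This proves \eqref{eq:order}.
\end{proof}

\end{document}
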